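\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bP}{\mathbf P}\newcommand{\bQ}{\mathbf Q}\newcommand{\one}{\mathbf 1}
\newcommand{\Gd}{\check G}\newcommand{\Hd}{\check H}\newcommand{\Ad}{\check A_0}
\newcommand{\pos}{\Lambda^{\mathrm{pos}}}\newcommand{\pH}{{}^pH}
\newcommand{\IC}{\operatorname{IC}}\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\Rep}{\operatorname{Rep}}\newcommand{\Res}{\operatorname{Res}}
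\newcommand{\Bun}{\operatorname{Bun}}\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Spherical varieties and Langlands duality over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an affine spherical variety for a complex reductive group $G$. Gaitsgory and Nadler identified a category of complex perverse sheaves on the space of meromorphic quasimaps into $X$ with the representations of a subgroup of the dual group $\Gd$. We prove such an equivalence with coefficients in any field and, after passing to a Serre quotient, in any noetherian ring of finite global dimension. The subgroup is a split reductive group scheme $\Hd\subset\Gd$ over $\ZZ$ whose simple coroots are the normalized spherical roots of $X$. No prime is excluded.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

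\section{Introduction}

\subsection{Overview}
Let $G$ be a connected reductive complex algebraic group, and let $X$ be an affine $G$-variety on which a Borel subgroup has an open orbit. To such a \emph{spherical} variety, Gaitsgory and Nadler \cite{GN} attach a reductive subgroup of the complex dual group. They let the Satake category act on a basic perverse sheaf on the space $Z$ of meromorphic quasimaps from a curve to $X$. The resulting sheaves form the category of representations of the subgroup. When $X$ is a group, this is the geometric Satake equivalence with complex coefficients.

Mirkovi\'c and Vilonen \cite{MV} proved the Satake equivalence with arbitrary coefficients, and so obtained $\Gd$ over $\ZZ$. This paper does the same for every affine spherical variety.

Both the tensor product and the fiber functor of \cite{GN} rely on semisimplicity, so a different construction is needed. A generic reduction of a quasimap to a parabolic subgroup determines a divisor on the curve. Our fiber functor takes vanishing cycles for the center of mass of this divisor. It is exact because the critical points can be found explicitly, even on a compactification, by an argument that does not involve the coefficients. Its compatibility with convolution then produces the group directly.

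\medskip

The root datum that we find is the one proposed by Sakellaridis and Venkatesh \cite{SV}, on the weight lattice of the maximal torus of \cite{GN}. Knop and Schalke \cite{KS} constructed combinatorially a homomorphism from their dual group to $\Gd$, and observed that it is defined over $\ZZ$. For real groups, the theory with complex coefficients is due to Nadler \cite{Na}. Integral Tannakian groups need not be reductive at the prime $2$, as the ramified Satake equivalence of \cite{ALRR} shows. Part of our work is to rule this out.

Several ideas are borrowed. The local model comes from \cite{GN}, and its compactification was studied by Sakellaridis and Wang \cite{SW}. The critical points lie on the flats of Knop \cite{Kn}. The filtration of a convolution by semi-infinite orbits is that of Braverman and Gaitsgory \cite{BG}. Microlocal invariants were related to weight multiplicities by Evens and Mirkovi\'c \cite{EM}, and our exactness statement is modeled on the generic vanishing theorem of Gabber and Loeser \cite{GL}. As in \cite{MV}, reductivity over $\ZZ$ is deduced from a theorem of Prasad and Yu \cite{PY}.

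\subsection{Summary}
The notation below is recalled in Sect.~\ref{s:qm}. The variety $X$ determines a Levi subgroup $L\subset G$, a subtorus $\Ad\subset\Gd$ with character lattice $\Lambda_0$, a valuation cone $\cV$, and a set $\Sigma_X$ of spherical roots, normalized to be primitive in the root lattice of $G$. Each $\theta\in\cV\cap\Lambda_0$ labels a stratum of $Z$, with intersection cohomology sheaf $\IC^\theta$. Put $\delta=\IC^0$. For a representation $V$ of $\Gd$ with Satake sheaf $\cA_V$, put
$$\Conv(V)=\bigoplus_i\pH^i(\delta*\cA_V).$$
For a field $k$, let $\bQ(Z,k)$ be the category of subquotients of the sheaves $\Conv(V)$, taken among equivariant perverse sheaves with coefficients in $k$.

\begin{thm}\label{main}
There is a split reductive closed subgroup scheme $\Hd\subset\Gd$ over $\ZZ$, with maximal torus $\Ad$ and simple coroots $\Sigma_X$, such that the following hold for every field $k$.
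\begin{enumerate}
\item There is an equivalence $\omega:\bQ(Z,k)\simeq\Rep(\Hd_k)$ which identifies $\Conv$ with restriction from $\Gd_k$. The cocharacter $2\rho_L$ centralizes $\Hd$, and $\pH^i(\delta*\cA_V)$ corresponds to its weight space of weight $i$ in $V$.
\item The simple objects of $\bQ(Z,k)$ are exactly the sheaves $\IC^\theta$, for $\theta\in\cV\cap\Lambda_0$. The module $\omega(\IC^\theta)$ has lowest weight $\theta$.
\end{enumerate}
\end{thm}

For $k=\CC$, the category is that of \cite{GN} (see Remark~\ref{compare}), and part (2) is Conjecture 7.3.2 of \cite{GN}. We need this case as an input, and prove it in Sect.~\ref{s:roots}.

Now let $R$ be a commutative noetherian ring of finite global dimension. The exact functor $\omega$ is still defined. The reduction of the integral sheaf $\delta$ modulo a prime need not be simple, and $\omega$ kills its extra constituents. We therefore define $\bQ(Z,R)$ to be the category of subquotients of the sheaves $\Conv(V)$, with $V$ projective over $R$, modulo the Serre subcategory killed by $\omega$. Over a field this Serre subcategory is zero.

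\begin{thm}\label{mainR}
The functor $\omega$ is an equivalence from $\bQ(Z,R)$ to the category of representations of $\Hd_R$ on finitely generated $R$-modules. It identifies $\Conv$ with restriction from $\Gd_R$.
\end{thm}

\part{Main constructions}

In Sect.~\ref{s:qm} we introduce quasimaps and equivariant sheaves. In Sect.~\ref{s:conv} we state the geometric properties of the fiber functor, to be proved in Parts 2 and 3. In Sect.~\ref{s:tann} we deduce the main theorems from them.

\section{Quasimaps}\label{s:qm}

\subsection{Spherical varieties}
We let $G$ act on the right, and fix $T\subset B\subset G$. Let $X^+$ be the open $B$-orbit, let $X^\circ\simeq S\backslash G$ be the open $G$-orbit, and let $P=UL$ be the stabilizer of $X^+$. We recall some facts from \cite{BLV} and \cite[Sect.~3]{GN}.

Let $\varphi_\lambda\in\CC[X]$ be the highest weight vectors. Their weights $\lambda$ form a monoid, which defines a toric variety $\overline A$ with open torus $A$, and the $\varphi_\lambda$ define a map $a:X\to\overline A$. We have $X^+=a^{-1}(A)$, and $X^+\to A$ is a principal $U$-bundle. The group $P$ acts on $A$ through a surjection $p\mapsto\bar p$. Put $Q=\ker(L\to A)$.

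Let $\Lambda_T$ and $\Lambda$ be the coweight lattices of $T$ and $A$, and let $q:\Lambda_T\to\Lambda$ be the projection. Its image $\Lambda_0$ is the character lattice of a subtorus $\Ad\subset\check T$. The monoid $\pos\subset\Lambda$ of elements nonnegative on all the weights $\lambda$ is strictly convex. The map $q$ kills the coroots of $L$, and sends the other positive coroots to $\pos\setminus0$.

The \emph{type} of a loop $x\in X^\circ(\CC((t)))$ is the order $\theta\in\Lambda$ of $a(xg)$ for generic $g\in G$. Thus $\langle\lambda,\theta\rangle$ is the least order along $x$ of a function in the $G$-module generated by $\varphi_\lambda$. By Luna and Vust \cite{LV}, \cite[Theorem 3.3.1]{GN}, the type is a bijection from the set of $G(\CC[[t]])$-orbits onto $\cV\cap\Lambda$, where
$$\cV=\{\theta:\langle\gamma,\theta\rangle\le0\text{ for all }\gamma\in\Sigma_X\}.$$
Fix a scalar product on weights invariant under the Weyl group of $G$. By Brion \cite{Br}, $\Sigma_X$ is a base of a root system. In particular, $(\gamma,\gamma')\le0$ for distinct $\gamma,\gamma'\in\Sigma_X$.

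\subsection{Definition}
Fix a smooth complete connected curve $C$ and a point $c\in C$. The ind-stack $Z$ classifies a $G$-bundle $\cP$ on $C$ and a section $\sigma$ of the associated $X$-bundle on $C\setminus c$ which lies generically in $X^\circ$. Where $\sigma$ lies in $X^\circ$, it is \emph{nondegenerate}, and the data amount to an $S$-bundle. Bounding the pole at $c$ writes $Z$ as a union of algebraic stacks $Z_n$.

For $\theta\in\cV\cap\Lambda$, let $Z^{\ge\theta}$ be the closed substack where the type at $c$ lies in $\theta+\pos$. The \emph{local stratum} $Z^\theta$ is its reduced open substack where the type is $\theta$ and $\sigma$ is nondegenerate away from $c$. For example, $Z^0=\Bun_S$.

\subsection{Equivariant sheaves}\label{ss:equiv}
A \emph{family} is a holomorphic map from an analytic space $Y$ to some $Z_n$. A \emph{local isomorphism} between two families is an isomorphism of the pairs $(\cP,\sigma)$ over $\Omega\times Y$, where $\Omega\subset C$ is an open set containing $c$ and all degenerate points of both families. We allow $\Omega$ to shrink, so locally on $Y$ it may be taken to be a union of discs. A \emph{correspondence} is a local isomorphism between two families $b_1,b_2:N\to Z_n$ which are smooth maps, say of relative dimensions $d_1,d_2$.

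\begin{defn}
An \emph{equivariant} perverse sheaf is an algebraically constructible perverse sheaf $F$ of $R$-modules on some $Z_n$, with an isomorphism $b_1^*F[d_1]\simeq b_2^*F[d_2]$ for each correspondence. These isomorphisms must be compatible with morphisms and compositions of correspondences, and tautological when $\Omega=C$. We write $\bP(Z,R)$ for the resulting abelian category.
\end{defn}

Holomorphic bundles on an open Riemann surface are rigid. Hence, locally on $Y$, the $S$-bundle of a family is constant near $\partial\Omega$. Let $\Xi$ be a finite-dimensional space of sections of its adjoint bundle there. Regluing along $\partial\Omega$ by $\exp(\xi)$, for $\xi\in\Xi$, extends the family to $Y\times\Xi$.

\begin{lem}\label{reglue}
Suppose that $Y$ is formally smooth at $y$ over the deformations of the restriction of its quasimap to $\Omega$. If $\Xi$ is large enough, then $Y\times\Xi\to Z_n$ is smooth at $(y,0)$.
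\end{lem}

\begin{proof}
Consider a lifting problem along a small extension of Artin rings. By assumption we can solve it over $\Omega$. Outside $\Omega$, deformations of $S$-bundles are trivial. The remaining discrepancy lies in $H^1$ of the coherent sheaf of infinitesimal automorphisms of $(\cP,\sigma)$ on $C$. This space is finite-dimensional and spanned by cocycles near $\partial\Omega$. Choose $\Xi$ surjecting onto it.
\end{proof}

It follows that any local isomorphism over $Y$ is locally pulled back from a correspondence. Indeed, embed $Y$ in a smooth chart $N$ for the first family, extend the gluing data of the second family to $N$, and apply the lemma. The same construction, applied to the union along $Y$ of two such correspondences, maps both to a third. So an equivariant structure gives a canonical isomorphism between $b_1^*F$ and a shift of $b_2^*F$ for every local isomorphism, locally on $Y$. In particular, \emph{$F$ is locally constant along any family which is locally isomorphic to a constant one.}

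By the theorem of Luna and Vust and Artin approximation, any two points of $Z^\theta$ are locally isomorphic. Therefore $Z^\theta$ is smooth, and equivariant sheaves are locally constant along it. The intermediate extension $\IC^\theta$ of the constant sheaf on $Z^\theta$ is canonically equivariant.

\section{Convolution}\label{s:conv}

\subsection{Convolution of sheaves}
Representations $V$ of $\Gd_R$ will always be finitely generated and projective over $R$. The Satake sheaf $\cA_V$ is then flat, so twisted product with it is $t$-exact \cite{MV,BR}. The Hecke stack classifies a quasimap $(\cP',\sigma)$ and a modification $\cP$ of $\cP'$ at $c$. The convolution $F*\cA$ is the pushforward of $F\widetilde\boxtimes\cA$ along the map to $(\cP,\sigma)$, which is proper on the support.

Correspondences lift to the Hecke stack. There the two pullbacks of the perverse sheaf $F\widetilde\boxtimes\cA$ are canonically identified locally, hence globally. Pushforward and perverse truncation preserve such identifications. Thus the sheaves $\pH^i(F*\cA)$ are equivariant, and the same holds for iterated convolutions and their truncations.

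\begin{rem}\label{compare}
In \cite{GN} the point $c$ moves, equivariance refers to algebraic modifications, and only quasimaps with trivial generic $\pi_0(S)$-bundle are kept. Their category is semisimple. Its simple objects restrict over $c$ to the summands of our sheaves $\IC^\theta$ on which this bundle is trivial \cite[Sects.~4.2, 15.1]{GN}. Convolution does not change the $\pi_0(S)$-bundle. So for $k=\CC$, each $\theta$ occurs in $\Conv(V)$ with the same multiplicity in both settings.
\end{rem}

\subsection{The fiber functor}
In Sect.~\ref{ss:fiber} we define a full subcategory of $\bP(Z,R)$ which is closed under sums and subquotients and contains every $\Conv(V)$. On it we define an exact functor $\omega=\bigoplus_\mu\omega^\mu$ to $\Lambda_0$-graded $R$-modules, and we prove the following.

\begin{thm}\label{fiber}
There is a natural isomorphism $\omega(\Conv(V))\simeq V$. It matches the grading with the weights of $\Ad$, and the perverse degree with the weights of $2\rho_L$.

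Call a submodule $M\subset V$ \emph{admissible} if $M=\omega(F)$ for a subobject $F\subset\Conv(V)$.
\begin{enumerate}
\item If $M\subset V$ is admissible, so is $M\otimes V'\subset V\otimes V'$, for every representation $V'$.
\item If $M\subset V$ is admissible, so is the image of $M\otimes R'\to V\otimes R'$, for every homomorphism of coefficient rings $R\to R'$.
\item If $R=\ZZ$ and $M\subset V\otimes\QQ$ is admissible, so is $M\cap V$.
\end{enumerate}
\end{thm}

The next result will be proved in Sect.~\ref{s:supp}.

\begin{prop}\label{simples}
Let $k$ be a field.
\begin{enumerate}
\item Every nonzero object of $\bQ(Z,k)$ has a subquotient $\IC^\theta$ with $\theta\in\cV\cap\Lambda_0$.
\item If $\IC^\theta\in\bQ(Z,k)$, then $\omega^\theta(\IC^\theta)$ is a line, and all weights of $\omega(\IC^\theta)$ lie in $\theta+\pos$.
\item If $\omega(F)=\omega^0(F)$, then $F$ is a sum of copies of $\delta$.
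\item If $k=\QQ$, then $\bQ(Z,k)$ is semisimple.
\end{enumerate}
\end{prop}

By (1) and (2), $\omega$ is faithful on $\bQ(Z,k)$.

\section{Tannakian formalism}\label{s:tann}

\subsection{Coefficients in a field}
Admissible submodules are stable under sums and intersections, and under images and inverse images by maps of representations. The regular representation $\cO=R[\Gd]$ is a union of finite free subrepresentations defined over $\ZZ$. We call a submodule of $\cO$, or of a similar union, admissible if it meets each of these in an admissible submodule. Let $\epsilon$ be the counit of $\cO$.

\begin{prop}\label{field}
For each field $k$ there is a closed subgroup scheme $H_k\subset\Gd_k$ such that $\omega$ induces an equivalence $\bQ(Z,k)\simeq\Rep(H_k)$ identifying $\Conv$ with restriction. It contains $\Ad$ and commutes with $2\rho_L$. Its ideal $I_k$ is the largest admissible subspace of $\ker\epsilon$.
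\end{prop}

\begin{proof}
Since $\omega$ is exact and faithful, $\bQ(Z,k)$ is the category of finite-dimensional comodules over a coalgebra $\mathcal B$, and $\Conv$ is given by a map of coalgebras $\cO\to\mathcal B$ \cite[Sect.~2]{DM}. This map is surjective, because every object is a subquotient of some $\Conv(V)$. The admissible subspaces are the $\mathcal B$-subcomodules, and the kernel $I_k$ is the largest one contained in $\ker\epsilon$.

By Theorem~\ref{fiber}(1), $I_k\otimes\cO$ is admissible. Hence so is its image $I_k\cO$ under multiplication. This image lies in $\ker\epsilon$, so $I_k$ is an ideal. Thus $H_k=\operatorname{Spec}\mathcal B$ is a closed submonoid of $\Gd_k$, and therefore a subgroup. Admissible subspaces are $\Lambda_0$-graded, so $\Ad\subset H_k$. The weight spaces of $2\rho_L$ are admissible, so $H_k$ commutes with it.
\end{proof}

This makes $\bQ(Z,k)$ a tensor category and $\Conv$ a tensor functor. Concretely, the product of subobjects of $\Conv(V)$ and $\Conv(V')$ is the intersection in $\Conv(V\otimes V')$ of their convolutions with $\cA_{V'}$ and $\cA_V$. This is visible from the proof of Theorem~\ref{fiber}(1).

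\begin{lem}\label{chamber}
Let $k$ be $\QQ$ or algebraically closed. Then $H_k$ is connected, and the reductive quotient $\overline H_k$ of $(H_k)_{\mathrm{red}}$ has maximal torus $\Ad$. The $\theta$ with $\IC^\theta\in\bQ(Z,k)$ span the antidominant chamber of $\overline H_k$. The group $H_\QQ$ is reductive, and all its antidominant weights occur.
\end{lem}

\begin{proof}
For $k=\QQ$, the category is semisimple with absolutely simple objects, so we may extend scalars to $\overline\QQ$. A representation of $\pi_0(H_k)$ has only the weight zero, so it is trivial by Proposition~\ref{simples}(3). Hence $H_k$ is connected.

Choose a cocharacter $\chi$ of $\Ad$ positive on $\pos\setminus0$. Choose a maximal torus $T'\supset\Ad$ of $\overline H_k$, and a Borel subgroup for which $\chi$ is dominant. In characteristic $p$, a high power of Frobenius maps $H_k$ onto a Frobenius twist of its reduced subgroup. So for a fixed power $e$ of $p$, each antidominant weight $\lambda$ of $T'$ gives a simple $H_k$-module with lowest weight $e\lambda$. In characteristic zero, take $e=1$.

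By Proposition~\ref{simples}, this module is $\omega(\IC^\theta)$, where $\theta$ is the restriction of $e\lambda$ to $\Ad$. Thus restriction to $\Ad$ is injective on antidominant weights, and $T'=\Ad$. Conversely, if $\IC^\theta$ occurs, then $\theta$ is the unique $\chi$-minimal weight of a module, so it is antidominant.
\end{proof}

The following will be proved in Sect.~\ref{s:roots}.

\begin{thm}\label{rational}
The category $\bQ(Z,\QQ)$ contains $\IC^\theta$ for every $\theta\in\cV\cap\Lambda_0$. The set of simple coroots of $H_\QQ$ is $\Sigma_X$.
\end{thm}

\subsection{The associated subgroup: proof of Theorem~\ref{main}}
Define $\Hd$ to be the schematic closure of $H_\QQ$ in $\Gd$. It is flat over $\ZZ$, with ideal $I=I_\QQ\cap\ZZ[\Gd]$. By Theorem~\ref{fiber}(2) and (3), $I\otimes R$ is admissible for every $R$. In particular, $H_k\subset\Hd_k$ for every field $k$.

Let $\theta\in\cV\cap\Lambda_0$, and take an $\Hd$-stable lattice in the simple $H_\QQ$-module of lowest weight $\theta$. Tensoring with $k$ gives an $H_k$-module which has the weight $\theta$, and whose weights all lie in $\theta+\pos$. One of its constituents must be $\IC^\theta$. This proves (2).

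Suppose that $k$ is algebraically closed. By Lemma~\ref{chamber}, the groups $\overline H_k$ and $H_\QQ$ have the same maximal torus and the same chamber $\cV$. Their Weyl groups act on $\Ad$ through elements of the Weyl group of $\Gd$. So both are generated by the orthogonal reflections in the walls of $\cV$. Therefore
$$\dim\overline H_k=\dim H_\QQ=\dim\Hd_k,$$
and $\overline H_k=(H_k)_{\mathrm{red}}$ is the reduced identity component of $\Hd_k$.

Let $\alpha$ be the simple root of $H_\QQ$ with coroot $\gamma\in\Sigma_X$. The corresponding simple coroot of $\overline H_k$ comes from a homomorphism $SL_2\to\Gd_k$, so it lies in the root lattice of $G$. As $\gamma$ is primitive, it equals $m\gamma$ for a positive integer $m$. The corresponding root is $\alpha/m$. By flatness, the weights of $\Ad$ acting by conjugation on $k[\Hd]$ lie in the root lattice of $H_\QQ$. Hence $m=1$, and the two root data agree.

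We now apply \cite[Theorem 1.2]{PY}. It states that a flat affine group scheme of finite type over a discrete valuation ring is reductive, provided that its generic fiber is connected reductive and the reduced identity component of its geometric special fiber is reductive with the same root datum. So $\Hd$ is reductive over $\ZZ$. It is split since it contains $\Ad$. As $\Hd_k$ is smooth and connected, $H_k=\Hd_k$.

For an arbitrary field $k$, Theorem~\ref{fiber}(2) gives $H_{\bar k}\subset(H_k)_{\bar k}\subset\Hd_{\bar k}$. So again $H_k=\Hd_k$. \qed

\subsection{Arbitrary coefficients: proof of Theorem~\ref{mainR}}
We claim that a submodule $M\subset V$ is admissible if and only if it is $\Hd_R$-stable. Write $I$ for $I\otimes R$. The coaction $\varrho:V\to V\otimes\cO$ is a map of representations, with $\Gd$ acting only on the second factor of the target. The submodule $M\otimes\cO+V\otimes I$ is admissible for any $M$. If $M$ is stable, it is the inverse image of this submodule, so it is admissible.

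Conversely, let $M$ be admissible. Then $K=\varrho(M)+V\otimes I$ is admissible, and $(1\otimes\epsilon)K\subset M$. Choose a filtration $M=M_0\subset\dots\subset M_r=V$ with $M_i/M_{i-1}\simeq R/\mathfrak p_i$ for prime ideals $\mathfrak p_i$. We show by descending induction that
$$K\subset M_i\otimes\cO+V\otimes I.$$
Assume this for some $i>0$. Choose a surjection $R^n\to M_i$, and a map $R^n\to R$ lifting the projection to $R/\mathfrak p_i$. Pull $K$ back to $R^n\otimes\cO$ and push it forward to $\cO$. We obtain an admissible $K'$ with $\epsilon(K')\subset\mathfrak p_i$. Over the residue field of $\mathfrak p_i$, it spans an admissible subspace of $\ker\epsilon$. By Proposition~\ref{field} and Theorem~\ref{main}, this subspace lies in the ideal of $\Hd$. Since $\cO/I$ is flat, $K'\subset\mathfrak p_i\cO+I$. This gives the assertion for $i-1$. For $i=0$ it says that $M$ is stable, and the claim follows.

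The functor $\omega$ is exact and faithful on $\bQ(Z,R)$. By the claim, it identifies the subobjects of a subquotient of $\Conv(V)$ with the $\Hd_R$-submodules of the corresponding subquotient of $V$. Applying this to graphs shows that $\omega$ lifts to a fully faithful functor to $\Rep(\Hd_R)$. Finally, any representation $M$ embeds in $M\otimes R[\Hd]$, a quotient of some $R^n\otimes\cO$. So it is a subquotient of some $V$. \qed

\part{The local model}

In Sect.~\ref{s:local} we recall the local model and compactify it. In Sect.~\ref{s:van} we locate the critical points of the center of mass. In Sect.~\ref{s:hecke} we compute the effect of convolution and prove Theorem~\ref{fiber}.

\section{Construction of the local model}\label{s:local}

\subsection{Parabolic reductions}
Let $W$ classify a point of $Z$ together with a $P$-reduction of $\cP$ for which $\sigma$ lies generically in $X^+$. Let $\cM$ classify an $L$-bundle $\cE$ and a section $a$ of the associated $\overline A$-bundle on $C\setminus c$ which lies generically in $A$. We have maps
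$$Z\xleftarrow{\ r\ }W\xrightarrow{\ \pi\ }\cM.$$
The divisor $\dv(a)$ is $\Lambda$-valued, with coefficients in $\pos$ away from $c$. Off $c$ and this divisor, a point of $W$ or $\cM$ amounts to a $Q$-bundle. Local isomorphisms are defined as before, with $\Omega$ containing the divisor.

Let $\cM_0^\mu\subset\cM$ be the locus where $\dv(a)=\mu c$, and let $\cM_0$ be the union of these loci. The stack $\cM_0^\mu$ is a fiber of $\Bun_L\to\Bun_A$. It is smooth, it is nonempty exactly when $\mu\in\Lambda_0$, and all its points are locally isomorphic. We have $\cM_0^0=\Bun_Q$.

For a complex $F$ on $Z$, put $F_W=r^*F[d]$. Here $d=\chi(C,\mathfrak g/\mathfrak p)$ is the virtual relative dimension of $\Bun_P\to\Bun_G$.

\begin{lem}\label{pull}
If $F\in\bP(Z,R)$, then $F_W$ is perverse and equivariant. The sheaf $\delta_W$ is the intersection cohomology sheaf of $r^{-1}(Z^0)$.
\end{lem}

\begin{proof}
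A $P$-reduction over a union of discs extends to any infinitesimal deformation. So a smooth chart $N$ of $W$ satisfies the hypothesis of Lemma~\ref{reglue}. The smooth map $N\times\Xi\to Z_n$ has relative dimension $\dim(N/W)+\dim\Xi+d$, and the pullback of $F$ is constant along $\Xi$. This gives perversity and the description of $\delta_W$. The canonical local identifications of Sect.~\ref{ss:equiv} then glue to an equivariant structure.
\end{proof}

\subsection{The flat}
Fix an injective homomorphism $h:\Lambda\to\CC$. We regard it as a character of $\mathfrak p$, and as an element of $\mathfrak g^*\simeq\mathfrak g$ central in $\mathfrak l$. Its centralizer in $G$ is $L$.

For $x\in X^+$, let $m(x)\in\mathfrak g^*$ send $\xi$ to the derivative of $\langle h,\log a\rangle$ at $x$ along $\xi$. Then $m$ is a $P$-equivariant map to $h+\mathfrak u$, on which $U$ acts simply transitively. So the \emph{flat} $X_h=m^{-1}(h)$ is an $L$-orbit mapping isomorphically onto $A$; compare \cite{Kn}. Let $x_0\in X_h$ be the point over $1$. We take $S$ to be its stabilizer, so that $S\cap P=Q$.

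Off the divisor, the condition $\sigma\in X_h$ reduces the $P$-bundle of a point of $W$ to $L$. We call the point \emph{split} if this reduction extends over $C$. A split point is determined by $(\cE,a)$, and $\pi$ is a closed embedding on the split locus. There is a split point over each point of $\cM_0$.

\subsection{Compactification}
Let $\overline{G/U}$ be the affine closure of $G/U$. Define $\overline W$ like $W$, replacing the $P$-reduction by an $L$-bundle $\cE$ and a section $s$ of the $\overline{G/U}$-bundle associated with $(\cP,\cE)$. The map $(x,s)\mapsto a(xs)$ extends to $X\times\overline{G/U}\to\overline A$. We require that $a(\sigma s)$ lie generically in $A$. This gives an open embedding $j:W\to\overline W$ and an extension $\bar\pi:\overline W\to\cM$ of $\pi$.

\begin{lem}\label{boundary}
If $a(xs)\in A$, then $s\in G/U$.
\end{lem}

\begin{proof}
Take $\lambda$ in the interior of the weight monoid. If $x\notin X^\circ$, then $\varphi_\lambda(xs)$ vanishes identically in $s$. So we may assume $x=x_0$. The nonvanishing locus of $\varphi_\lambda(x_0s)$ in $G/U$ is $(S\times L)/Q$, which is affine. Its ring of functions is the localization of $\CC[G/U]$ at this function. Hence it is the whole nonvanishing locus in $\overline{G/U}$.
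\end{proof}

Thus a point of $\overline W$ identifies $\cP$ with $\cE\times^LG$ away from $c$ and $\dv(a)$, and this identification determines $s$ and $\sigma$. Their regularity is a closed condition. So $\overline W$ is closed in a Beilinson--Drinfeld Grassmannian over $\cM$, and $\bar\pi$ is ind-proper. Since $\Bun_P\to\Bun_L$ is of finite type, so is $r^{-1}(Z_n)\to\cM$. Therefore $j_!F_W$ has support proper over $\cM$.

\section{Vanishing cycles}\label{s:van}

\subsection{The center of mass}
Fix a disc $\Delta$ around $c$, with a coordinate $t$ vanishing at $c$. Where $\dv(a)=\sum\mu_p\,p$ avoids $\partial\Delta$, put
$$f=\sum_{p\in\Delta}\langle h,\mu_p\rangle\,t(p)=\frac1{2\pi i}\oint_{\partial\Delta}t\,\langle h,d\log a\rangle .$$
Let $\phi_f$ be the vanishing cycles functor, normalized to be $t$-exact and to be the identity on sheaves supported in $f^{-1}(0)$. It commutes with smooth pullback and proper pushforward. On the open set $\cM_\Delta$ where the whole divisor lies in $\Delta$, define
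$$\Phi(F)=\phi_f(\pi_!F_W)=\bar\pi_*\phi_f(j_!F_W).$$
Write $\Phi^\mu(F)$ for its restriction to divisors of degree $\mu$.

A \emph{flow} is a holomorphic deformation $b:N\times D\to N$ of the identity of a smooth chart $N$, with parameter $\varepsilon$ in a small disc $D$. We construct flows by deforming the data over $\Delta$ and gluing to the unchanged data outside. This is possible because near $\partial\Delta$ the data amount to a $Q$-bundle, which is rigid.

\begin{lem}\label{flow}
Suppose that a complex $K$ on $N$ is locally constant along the orbits of a flow. If $\partial_\varepsilon(f\circ b)\ne0$ at $(w,0)$, then $\phi_f(K)_w=0$.
\end{lem}

\begin{proof}
The map $(b,\varepsilon)$ is a local automorphism of $N\times D$, so $b$ is smooth. The complex $b^*K$ is pulled back from $N$ by \cite[Proposition 2.7.8]{KaS}. Near $(w,0)$, the projection to $N$ and the function $f\circ b$ identify $N\times D$ with an open subset of $N\times\CC$. Hence $b^*K$ has no vanishing cycles for $f\circ b$.
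\end{proof}

\subsection{Exactness}

\begin{prop}\label{exact}
Let $F\in\bP(Z,R)$. Over $\cM_\Delta$, the complex $\phi_f(j_!F_W)$ is supported on the split locus of $W$. Consequently $\Phi(F)$ is perverse, and $\Phi$ is exact.
\end{prop}

\begin{proof}
Consider a point of $\overline W$ with nonzero vanishing cycles, and trivialize $\cP$ and $\cE$ over $\Delta$. Put
$$\eta=\operatorname{Ad}(s)\,m(\sigma s).$$
This is a meromorphic function on $\Delta$ with values in the coadjoint orbit of $h$.

First replace $s$ by $\exp(\varepsilon\xi)s$, for a holomorphic $\mathfrak g$-valued function $\xi$. This flow preserves $W$ and does not change $(\cP,\sigma)$ over $\Delta$. So $j_!F_W$ is locally constant along it. Integrating by parts, the derivative of $f$ is
$$-\frac1{2\pi i}\oint\langle\eta,\xi\rangle\,dt.$$
By Lemma~\ref{flow} this vanishes for all $\xi$, so $\eta$ is holomorphic. The orbit of $h$ is closed, so we may change the trivialization of $\cP$ to make $\eta=h$. Then $\operatorname{Ad}(s)^{-1}h\in h+\mathfrak u$. It follows that $s$ is a meromorphic map $l$ to $L\subset G/U$, and that $\sigma$ takes values in $X_h$. Thus $a(\sigma s)=a(\sigma)\bar l$.

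Next replace $s(t)$ by $s(t+\varepsilon)$. The sheaf is locally constant along this flow for the same reason. The derivative of $f$ is $-\langle h,\deg\bar l\rangle$, so $\deg\bar l=0$. But $\bar l=a(x_0s)$ is a regular map to $\overline A$, so its divisor has coefficients in $\pos$. By strict convexity, this divisor is zero. By Lemma~\ref{boundary}, $s$ takes values in $G/U$, hence in $L$. So the point lies in $W$ and is split.

On $W$, the complex $\phi_f(F_W)$ is perverse by Lemma~\ref{pull}, and $\pi$ is a closed embedding on its support.
\end{proof}

\subsection{The basic sheaf}
Let $\delta_!$ be the extension by zero of the constant perverse sheaf on $Z^0$. Let $\one$ be the constant perverse sheaf on $\Bun_Q\subset\cM$.

\begin{prop}\label{unit}
The map $\delta_!\to\delta$ induces isomorphisms $\Phi(\delta_!)\simeq\Phi(\delta)\simeq\one$.
\end{prop}

\begin{proof}
Both complexes live on $Z^{\ge0}$, where the point $c$ plays no role. Translate all the data over $\Delta$ by $\varepsilon$. This flow preserves the nondegenerate locus, so both complexes are locally constant along it. In degree $\mu$, the derivative of $f$ is $-\langle h,\mu\rangle$. Hence $\Phi^\mu=0$ for $\mu\ne0$. In degree zero the divisor is zero, so the support is $\Bun_Q$ and $f=0$.
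\end{proof}

In the next lemma the divisor may have points outside $\Delta$.

\begin{lem}\label{lattice}
If $\phi_f((\delta*\cA)_W)$ is nonzero at $w\in W$, then the degree of $\dv(a)$ in $\Delta$ lies in $\Lambda_0$.
\end{lem}

\begin{proof}
By properness, there are nonzero vanishing cycles at some point of the Hecke stack over $w$. Such a point includes a bundle $\cP'$ in which $\sigma$ is regular. Trivialize $\cP'$ over $\Delta$, and deform only $\sigma$.

The flows $\sigma\exp(\varepsilon\xi)$ do not change $(\cP',\sigma)$ up to local isomorphism. As in Proposition~\ref{exact}, they show that $\eta$ is holomorphic in this trivialization. So we may assume that $\sigma$ lies in $X_h$ and that $s$ is a meromorphic map $l$ to $L$. The sheaf is also locally constant along the flow $\sigma(t+\varepsilon)$, as in Proposition~\ref{unit}. This gives $\deg a(\sigma)=0$. The degree in question is therefore $\deg\bar l$, which lies in $q(\Lambda_T)$.
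\end{proof}

\section{Convolution and the local model}\label{s:hecke}

\subsection{Compatibility with convolution}
Let $\Res=\bigoplus_{\nu\in\Lambda_0}\Res^\nu$ be the constant term functor to the Satake category of $L$, decomposed by the $q$-degree of the components of $\Gr_L$. It corresponds to restriction to $\check L$, and its tensor structure is defined by fusion \cite{MV,BR}. The Satake category of $L$ acts on sheaves on $\cM$ by modifying $\cE$ at $c$.

\begin{prop}\label{module}
There is an isomorphism $\kappa:\Phi(F)*\Res\cA\simeq\Phi(F*\cA)$, natural in the complex $F$ and in $\cA$. It is compatible with the unit and associativity constraints, with local isomorphisms, and with extension of scalars.
\end{prop}

\begin{proof}
Perform the modification at a variable point $y\in\Delta$, and then pull back to $W$ and apply $\pi_!$. Call the resulting complex $K$. It lives on the version of $\cM\times\Delta$ with a second pole at $y$.

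A $P$-reduction of the modified bundle induces one of the original bundle. Stratify by the $q$-degree $\nu$ of the induced modification of $L$-bundles. As in \cite{BG}, base change gives a finite filtration of $K$ whose pieces are the convolutions of $\pi_!F_W$ with $\Res^\nu\cA$ at $y$. The shift in the definition of $\Res$ is the difference of the two shifts $d$.

A modification of degree $\nu$ adds $\nu y$ to the divisor. Put $f_\nu=f-\langle h,\nu\rangle t(y)$. On the piece of degree $\nu'$, the functor $\phi_{f_\nu}$ is computed by the function $f+\langle h,\nu'-\nu\rangle t(y)$ applied to a sheaf constant in $y$. It gives zero if $\nu'\neq\nu$, and the convolution of $\Phi(F)$ with $\Res^\nu\cA$ if $\nu'=\nu$. Let $i$ be the inclusion of the locus $y=c$. The natural map $i^*\phi_{f_\nu}K\to\phi_fi^*K$ is then a map
$$\Phi(F)*\Res^\nu\cA\longrightarrow\Phi(F*\cA).$$
It is compatible with the filtrations and is an isomorphism on the piece of degree $\nu$. So the sum $\kappa$ of these maps is an isomorphism.

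For associativity, use two points $y_1,y_2$, the iterated Hecke stack, and the functions $f-\langle h,\nu_1\rangle t(y_1)-\langle h,\nu_2\rangle t(y_2)$. The same construction gives a map
$$\Phi(F)*\Res\cA_1*\Res\cA_2\longrightarrow\Phi(F*\cA_1*\cA_2).$$
We can restrict to $y_1=y_2=c$ in two steps. Passing through $y_1=c$, and filtering by $\nu_2$, shows that this map is $\kappa$ applied twice. Passing through $y_1=y_2$, and filtering by $\nu_1+\nu_2$, shows that it is $\kappa$ for $\cA_1*\cA_2$ composed with the tensor structure of $\Res$. For the latter, note that the pieces of the double filtration are the summands of the constant term of the fusion product. This is clear for $y_1\ne y_2$, and maps between fusion products are determined there.

The other compatibilities are immediate, since the construction takes place over $\Delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{fiber}}\label{ss:fiber}
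Call an equivariant perverse sheaf on $\cM_\Delta$ \emph{trivial} if it is supported on $\cM_0$ and is constant on each $\cM_0^\mu$, with local isomorphisms acting as the identity on its fiber. Equivariant subquotients of trivial sheaves are trivial. The functor $\omega$ is defined on those $F\in\bP(Z,R)$ for which $\Phi(F)$ is trivial, and $\omega^\mu(F)$ is the fiber on $\cM_0^\mu$. It is exact by Proposition~\ref{exact}.

Convolve a trivial sheaf with fiber $M$ with $\Res\cA_V$. Since $L(\CC[[t]])$ is connected, the perverse cohomology sheaves of the result are trivial, with total fiber
$$M\otimes H^*(\Gr_L,\Res\cA_V)=M\otimes V.$$
The cohomological degree is the weight of $2\rho_L$ on $V$. (The two projections of the Hecke stack of $L$ give isomorphic fiber functors: both are graded by weights, and $\check T$-torsors over $\ZZ$ are trivial.) Propositions~\ref{unit} and~\ref{module} now give $\omega(\Conv(V))\simeq V$, with the stated gradings.

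\smallskip
(1) Write $V_i$ for the weight spaces of $2\rho_L$, and put $K=\delta*\cA_V$ and $\cA'=\cA_{V'}$. Consider the maps
$$\pH^i(K)[-i]*\cA'\longleftarrow({}^p\tau_{\le i}K)*\cA'\longrightarrow K*\cA'=\delta*\cA_{V\otimes V'}.$$
On applying $\omega$ to total perverse cohomology, they become the obvious maps
$$V_i\otimes V'\longleftarrow V_{\le i}\otimes V'\longrightarrow V\otimes V'.$$
Indeed, Proposition~\ref{module} reduces this to the same statement for $\one$ and the group $L$. There it follows from the K\"unneth formula, after moving the second modification away from $c$.

In particular $V_{\le i}\otimes V'$ is admissible. By symmetry, so is $V\otimes V'_{\le j}$. Let $K_{ij}\subset\pH^{i+j}(({}^p\tau_{\le i}K)*\cA')$ be the inverse image of a subobject realizing the latter. Then $\omega(K_{ij})=V_i\otimes V'_j$. We obtain maps
$$\bigoplus_j\pH^j(\Conv(V)*\cA')\longleftarrow\bigoplus_{i,j}K_{ij}\longrightarrow\Conv(V\otimes V')$$
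which both induce the identity of $V\otimes V'$. If $F\subset\Conv(V)$ has $\omega(F)=M$, then the image of $\bigoplus_j\pH^j(F*\cA')$ on the left realizes $M\otimes V'$. Pull it back to the middle and take its image on the right.

\smallskip
(2), (3) By Propositions~\ref{unit} and~\ref{module}, replacing $\delta$ with $\delta_!$ does not change the admissible submodules: take images and inverse images. The complex $\delta_!*\cA_V$, the functor $\Phi$, and the identification with $V$ all commute with derived extension of scalars.

For (2), let $F\subset\bigoplus_i\pH^i(\delta_!*\cA_V)$ realize $M$. Take the image of $\pH^0(F\otimes^{\mathbf L}R')$ in the corresponding sheaf over $R'$. For (3), take the inverse image of a rational subobject under the map from the integral sheaf to the rational one. \qed

\part{Proofs}

In Sect.~\ref{s:supp} we determine the supports of objects of $\bQ(Z,k)$. In Sect.~\ref{s:roots} we compute the root datum in characteristic zero. Throughout this part the coefficients form a field.

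\section{Supports}\label{s:supp}

\subsection{The lowest weight}

\begin{lem}\label{lowest}
Let $\theta\in\cV\cap\Lambda_0$, and let $F\in\bP(Z,k)$ be supported on $Z^{\ge\theta}$. Then $\Phi^\mu(F)=0$ unless $\mu\in\theta+\pos$. The split points over $\cM_0^\theta$ lie over $Z^\theta$, and $\Phi^\theta(F)$ is the shifted pullback of $F|_{Z^\theta}$. If $\Phi^\theta(F)$ is trivial, then $F|_{Z^\theta}$ is constant, with its standard equivariant structure.
\end{lem}

\begin{proof}
Over $Z^{\ge\theta}$, the divisor $\dv(a)-\theta c$ has coefficients in $\pos$. This gives the first assertion. In degree $\theta$, the divisor equals $\theta c$. So the quasimap lies in $Z^\theta$, the function $f$ vanishes, and $\phi_f(F_W)=F_W$. Applying Proposition~\ref{exact} to $\IC^\theta$, we see that every such point of $W$ is split.

Take a germ at $c$ of a quasimap of type $\theta$. Call a germ $s$ of a $P$-reduction \emph{transverse} if $a(\sigma s)$ has order $\theta$. This is a nonempty Zariski open condition on $s(c)\in G/P$. Since $\theta\in\Lambda_0$, the $Q$-bundle that a transverse $s$ defines on the punctured disc is trivial. Extending it over $C\setminus c$, we get a point of $W$ of degree $\theta$ over $Z^\theta$, which is split. All points of $\cM_0^\theta$ are locally isomorphic, so the second assertion follows.

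Now suppose that $\Phi^\theta(F)$ is trivial, and let $z\in Z^\theta$. By the above, a transverse germ $s$ at $z$ identifies the fiber of $F$ at $z$ with that of $\Phi^\theta(F)$. Triviality shows that this does not depend on the chosen extension over $C\setminus c$. The construction works in families, so the identification is locally constant in $(z,s)$. Any two transverse germs at $z$ are joined by a connected family, so it does not depend on $s$. It is therefore a trivialization of $F|_{Z^\theta}$ compatible with all local isomorphisms.
\end{proof}

\subsection{Proof of Proposition~\ref{simples}}
Let $F$ be a nonzero subquotient of $\Conv(V)$.

We first show that a generic point $z$ of a component of its support is nondegenerate away from $c$. Suppose that it is degenerate at $p\ne c$. Then all nearby points of the support are degenerate near $p$. Lift $z$ to $W$. Let $\Omega_2$ be a small disc around $p$, and let $\Omega_1$ be a union of small discs around $c$ and the other points of the divisor.

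Locally on $\cM$, we can trivialize $\cE$ over $\Omega_1\sqcup\Omega_2$ so that the functions $\varphi_\lambda(a)$ are monic. Let $Y_i$ classify a monic $a$ over $\Omega_i$, together with a modification of the trivial $U$-bundle along its divisor and $c$ for which $\sigma$ is regular away from $c$. We get a local factorization $W\to Y_1\times Y_2$; compare \cite[Sect.~12]{GN}. This map is smooth, being a base change of $\Bun_L\to\Bun_A$.

If $\cA$ is simple, then $\delta\widetilde\boxtimes\cA$ is an intersection cohomology sheaf, and modification at $c$ affects only the first factor. So $(\delta*\cA)_W$ is locally pulled back from $K\boxtimes\IC(Y_2^\circ)$ for some complex $K$ on $Y_1$. Here $Y_2^\circ\subset Y_2$ is the locus where $\sigma$ is nondegenerate. Each component of the support of each constituent is the product of a subvariety of $Y_1$ and a component of the closure of $Y_2^\circ$. It is thus generically nondegenerate over $\Omega_2$. By d\'evissage the same holds for any $\cA$, which is a contradiction.

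By equivariance, some stratum $Z^\theta$ is therefore open in the support of $F$. So $F$ has a subquotient $F'=\IC(Z^\theta,\cL)$, for a nonzero equivariant local system $\cL$. Lift a point of $Z^\theta$ to a point $w\in W$ which is transverse at $c$, and take $\Delta$ small. Near $w$, the function $f$ vanishes on the support of $F'_W$. Hence $\phi_f(F'_W)$ is nonzero at $w$. By exactness, so is $\phi_f((\delta*\cA_V)_W)$. Lemma~\ref{lattice} gives $\theta\in\Lambda_0$.

Since $\Phi(F')$ is trivial, Lemma~\ref{lowest} shows that $F'$ is a sum of copies of $\IC^\theta$. This proves (1), and the same lemma gives (2).

In the situation of (3), all constituents of $F$ are isomorphic to $\delta$. So $F$ is the intermediate extension of $F|_{Z^0}$, which is constant by Lemma~\ref{lowest}.

For (4), the perverse sheaf underlying $\Conv(V)$ is semisimple by the decomposition theorem. Its decomposition according to the strata $Z^\theta$ is canonical, hence equivariant. Each piece is a sum of copies of some $\IC^\theta$ by Lemma~\ref{lowest}. \qed

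\section{The root datum}\label{s:roots}

In this section $k=\QQ$. We prove Theorem~\ref{rational}.

\subsection{Every stratum occurs}
Let $\theta\in\cV\cap\Lambda_0$ and $F=\IC^\theta$. Consider the antidominant coweights $\lambda\in\Lambda_T$ whose centralizer is exactly $L$. Let $V$ be the simple $\Gd$-module of lowest weight $\lambda$, and put $\theta'=q(\lambda)$. The $\Ad$-weights of $V$ lie in $\theta'+\pos$, and the weight $\theta'$ has multiplicity one. So $\theta'$ is antidominant for $H_\QQ$. Moreover, $\Res^{\theta'}\cA_V$ is an invertible skyscraper sheaf.

The center of $L$ surjects onto $A$, so the elements $\theta'$ span a cone of full dimension. We may thus choose $\lambda$ so that $\theta+\theta'$ is antidominant for $H_\QQ$. By Lemma~\ref{chamber}, the sheaf $F'=\IC^{\theta+\theta'}$ belongs to $\bQ(Z,\QQ)$.

A modification in the support of $\cA_V$ changes the least order of the module generated by $\varphi_\mu$ by at least $\langle\mu,\theta'\rangle$. So $F*\cA_V$ is supported on $Z^{\ge\theta+\theta'}$. By Proposition~\ref{module} and Lemma~\ref{lowest},
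$$\Phi^{\theta+\theta'}(F*\cA_V)\simeq\Phi^\theta(F)*\Res^{\theta'}\cA_V$$
is trivial of rank one, in perverse degree zero. Hence $F*\cA_V$ restricts to the constant perverse sheaf on $Z^{\theta+\theta'}$. The decomposition theorem gives a projection $F*\cA_V\to F'$ inducing an isomorphism on $\Phi^{\theta+\theta'}$.

Using the coevaluation map, form the composite
$$u:F\longrightarrow F*\cA_V*\cA_{V^*}\longrightarrow F'*\cA_{V^*}.$$
By Proposition~\ref{module}, $\Phi(u)$ is computed in the same way from the coevaluation map of $\Res\cA_V$. Its component
$$\Phi^\theta(F)\longrightarrow\Phi^{\theta+\theta'}(F')*\Res^{-\theta'}\cA_{V^*}$$
is an isomorphism of nonzero perverse sheaves. Since $\Phi$ is $t$-exact, $\pH^0(u)\ne0$.

By the decomposition theorem, $F'*\cA_{V^*}$ is a shifted summand of a convolution of $\delta$. So the constituents of some $\Conv(V'')$ include one supported on the closure of a component of $Z^\theta$. By Proposition~\ref{simples}, $\IC^\theta\in\bQ(Z,\QQ)$.

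Thus $\cV$ is the antidominant chamber of $H_\QQ$. As in Sect.~\ref{s:tann}, the coroots of $H_\QQ$ lie in the root lattice of $G$. So the simple coroots are positive integer multiples $m\gamma$ of the elements $\gamma\in\Sigma_X$. It remains to show that $m=1$.

\subsection{Cocharacters normalizing the group}

\begin{lem}\label{normalize}
Let $\lambda$ be a character of $L$ whose restriction to $Q$ extends to a character $\psi$ of $S$. Then $\lambda$, viewed as a cocharacter of $\check T$, normalizes $H_\QQ$.
\end{lem}

\begin{proof}
Fix $z\in\QQ^\times$. The locally constant function $\cP_S\mapsto z^{\deg\psi(\cP_S)}$ on $\Bun_S$ defines an automorphism of the perverse sheaf underlying $\delta$, and hence of $\Conv(V)$. Along a correspondence, the two degrees differ by a locally constant integer. So this automorphism commutes with the equivariant structure up to locally constant scalars. It therefore permutes the equivariant subobjects.

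Compute its effect on the fiber at a point $(\cE,a)\in\cM_0^\mu$. The part of $V$ coming from the component $\nu\in\pi_1(L)$ of $\Gr_L$ is obtained by integrating over $Q$-bundles of $\lambda$-degree $\deg\lambda(\cE)+\langle\lambda,\nu\rangle$. So the automorphism acts by $\lambda(z)$, up to a scalar on each $\Ad$-weight space. Admissible subspaces are graded, so $\lambda(z)$ permutes them. They determine $H_\QQ$.
\end{proof}

Let $\mathfrak n$ be the rational span of these $\lambda$ and of $2\rho_L$. It contains the characters of $A$ and of $G$. It contains $\rho$, because the determinant of $T_{x_0}X$ restricts to $Q$ as $\pm(2\rho-2\rho_L)$. It also contains the weight of any $B$-eigensection of a $G$-linearized line bundle on $X^\circ$.

\subsection{The length of the coroots}
Let $(e,m\gamma,e')$ be the $\mathfrak{sl}_2$-triple of a simple root of $H_\QQ$. An element $\lambda\in\mathfrak n$ preserves the line through $e$, say with eigenvalue $n$. Extend the scalar product to an invariant form on the Lie algebra of $\Gd$. Then $(\lambda,m\gamma)=n(e,e')$ and $(m\gamma,m\gamma)=2(e,e')$. Hence
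$$n=\frac1m\cdot\frac{2(\lambda,\gamma)}{(\gamma,\gamma)}.$$
On the other hand, $n$ is the value of $\lambda$ on a coroot of $G$. So it is an integer whenever $\lambda$ is integral on coroots.

Taking $\lambda=\gamma$ shows that $m$ divides $2$. It now suffices to find an integral $\lambda\in\mathfrak n$ for which $2(\lambda,\gamma)/(\gamma,\gamma)$ is odd. The normalized spherical roots are listed in \cite[Table 1]{KS}. We reproduce the list with a choice of $\lambda$, writing $\beta_i$ and $\varpi_i$ for simple roots and fundamental weights.
$$\begin{array}{llcc}
\text{support}&\gamma&\lambda&2(\lambda,\gamma)/(\gamma,\gamma)\\\hline
A_1&\beta_1&\rho&1\\
A_1\times A_1&\beta_1+\beta_1'&\rho&1\\
B_n&\beta_1+\dots+\beta_n&\rho&2n-1\\
C_n&\beta_1+2\beta_2+\dots+2\beta_{n-1}+\beta_n&\rho&2n-1\\
F_4&\beta_1+2\beta_2+3\beta_3+2\beta_4&\rho&11\\
G_2&2\beta_1+\beta_2&\rho&5\\\hline
A_n,\ n\ge2&\beta_1+\dots+\beta_n&\varpi_1&1\\
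D_n,\ n\ge3&2\beta_1+\dots+2\beta_{n-2}+\beta_{n-1}+\beta_n&\varpi_1&1\\
B_3&\beta_1+2\beta_2+3\beta_3&\varpi_3&1\\
G_2&\beta_1+\beta_2&\varpi_2&3
\end{array}$$

We must check that $\lambda\in\mathfrak n$ in the last four rows. There $\lambda$ is the fundamental weight of a simple root $\beta$ with $(\beta,\gamma)>0$. In particular $\beta$ is not a root of $L$. So its minimal parabolic moves some $B$-stable prime divisor $D\subset X^\circ$.

Suppose that another simple root $\beta'$ also moves $D$. By \cite[Proposition 3.2]{Lu}, there are two possibilities. Either $\beta$ and $\beta'$ are both spherical roots, or they are orthogonal and $\beta+\beta'\in\Sigma_X$. In the second case their coroots agree on the weights of $X$. In either case we obtain an element of $\Sigma_X$ other than $\gamma$ whose scalar product with $\gamma$ is positive. This is impossible.

So $\beta$ is the only simple root moving $D$. A multiple of $D$ is the divisor of a $B$-eigensection of a linearized line bundle. The weight of this section pairs nontrivially with the coroot of $\beta$, and with no other simple coroot. Hence $\lambda\in\mathfrak n$, and $m=1$. This proves Theorem~\ref{rational}. \qed

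\begin{thebibliography}{ALRR}
\bibitem[ALRR]{ALRR} P. Achar, J. Louren\c{c}o, T. Richarz and S. Riche, \emph{A modular ramified geometric Satake equivalence}, arXiv:2403.10651.
\bibitem[BR]{BR} P. Baumann and S. Riche, \emph{Notes on the geometric Satake equivalence}, arXiv:1703.07288.
\bibitem[BG]{BG} A. Braverman and D. Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).
\bibitem[Br]{Br} M. Brion, \emph{Vers une g\'en\'eralisation des espaces sym\'etriques}, J. Algebra 134 (1990).
\bibitem[BLV]{BLV} M. Brion, D. Luna and Th. Vust, \emph{Espaces homog\`enes sph\'eriques}, Invent. Math. 84 (1986).
\bibitem[DM]{DM} P. Deligne and J. Milne, \emph{Tannakian categories}, in Lecture Notes in Math. 900, Springer, 1982.
\bibitem[EM]{EM} S. Evens and I. Mirkovi\'c, \emph{Characteristic cycles for the loop Grassmannian and nilpotent orbits}, Duke Math. J. 97 (1999).
\bibitem[GL]{GL} O. Gabber and F. Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996).
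\bibitem[GN]{GN} D. Gaitsgory and D. Nadler, \emph{Spherical varieties and Langlands duality}, Moscow Math. J. 10 (2010); arXiv:math/0611323.
\bibitem[KaS]{KaS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem[Kn]{Kn} F. Knop, \emph{The asymptotic behavior of invariant collective motion}, Invent. Math. 116 (1994).
\bibitem[KS]{KS} F. Knop and B. Schalke, \emph{The dual group of a spherical variety}, Trans. Moscow Math. Soc. 78 (2017); arXiv:1702.08264.
\bibitem[Lu]{Lu} D. Luna, \emph{Vari\'et\'es sph\'eriques de type $A$}, Publ. Math. IH\'ES 94 (2001).
\bibitem[LV]{LV} D. Luna and Th. Vust, \emph{Plongements d'espaces homog\`enes}, Comment. Math. Helv. 58 (1983).
\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).
\bibitem[Na]{Na} D. Nadler, \emph{Perverse sheaves on real loop Grassmannians}, Invent. Math. 159 (2005).
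\bibitem[PY]{PY} G. Prasad and J.-K. Yu, \emph{On quasi-reductive group schemes}, J. Algebraic Geom. 15 (2006).
\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem[SW]{SW} Y. Sakellaridis and J. Wang, \emph{Intersection complexes and unramified $L$-factors}, J. Amer. Math. Soc. 35 (2022).
\end{thebibliography}

\end{document}
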